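# The Landau–Hopf Scenario and Other Routes to Chaos for Convection in a Fixed Container

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a viscous fluid heated from below in a three-dimensional container with insulated side walls. Several scenarios have been proposed for the passage from steady to irregular motion as the Rayleigh number grows. Given any dissipative one-parameter family of vector fields, we construct one container in which the Boussinesq equations follow that family, up to a $C^r$-small error, with the Rayleigh number as the only parameter. The description covers every weak solution. In particular, the Landau–Hopf scenario occurs with any finite number of frequencies.

## 1. Introduction

This paper concerns the motion of an incompressible fluid between a hot plate $z=-1$ and a cold plate $z=1$ under uniform gravity. We write $X=(X_1,X_2,z)$. A *container* is a bounded connected Lipschitz domain $\Omega\subset\{|z|<1\}$ whose boundary meets each plate in a set of positive area. Put $\Gamma=\partial\Omega\cap\{|z|=1\}$. In non-dimensional form, the velocity $u$, the pressure $p$, and the temperature $T$ satisfy

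$$
\begin{cases}
\mathrm{Pr}^{-1}(u_t+u\cdot\nabla u)+\nabla p=\Delta u+\mathrm{Ra}\,Te_3,\quad \nabla\cdot u=0&\text{in }\Omega,\\
T_t+u\cdot\nabla T=\Delta T&\text{in }\Omega,
\end{cases}\tag{1.1}
$$

$$
u=0\ \text{ on }\partial\Omega,\qquad T=-z\ \text{ on }\Gamma,\qquad \partial_nT=0\ \text{ on }\partial\Omega\setminus\Gamma. \tag{1.2}
$$

Here $\mathrm{Pr}$ and $\mathrm{Ra}$ are the Prandtl and Rayleigh numbers. In an experiment one fixes $\Omega$ and $\mathrm{Pr}$ and raises $\mathrm{Ra}$.

Landau [9] and Hopf [6] proposed that a fluid driven more and more strongly acquires new frequencies one at a time. Its stable regime is then successively a point, a cycle, a two-dimensional torus, and so on. Ruelle and Takens [19] argued that a strange attractor may intervene after a few steps. Further scenarios are compared by Eckmann [2]. Hopf verified his picture for a model equation. Kolesov, Rozov, and Sadovnichii [7] and Kulikov [8] established it for other classes of evolution equations.

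As for the equations of fluid motion, Vakulenko and Sudakov [25] and Vakulenko [24] used Poláčik's method of realization of vector fields [16] for two-dimensional convection. In [24], a given vector field is $C^1$-approximated on a locally attracting manifold by adjusting the viscosity, a distributed heat source, the boundary conditions, and a perturbation of gravity. Recently, Cadiot [1] gave a computer-assisted proof of a transverse homoclinic orbit for Kolmogorov flow at a specific viscosity. These results do not prescribe the succession of regimes along one physical parameter, and they do not describe all solutions. To our knowledge, it has remained open whether arbitrarily long Landau–Hopf sequences occur for (1.1)–(1.2), and more generally which routes these equations allow.

We will show that they allow every finite-dimensional dissipative route which persists under small smooth perturbations. Our containers consist of vertical towers joined by thin horizontal pipes, like the vessels in Stommel's box model [22]. We first justify a box model for all time. We then show that box models approximate any family of vector fields, although $\mathrm{Ra}$ enters them only as a common factor of all fluxes.

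Several ingredients come from earlier work. Ueno and Iguchi [23] justified thin film equations for all time by expressing the fluid variables through a slow unknown and closing an energy estimate for the error uniformly in the thickness. We use this technique in Sections 3 and 5. Reductions to ordinary differential equations in domains with thin channels were obtained by Morita [13] for reaction–diffusion systems, and Kirchhoff's law for thin pipes was justified by Marušić-Paloka [11]. Constructing invariant manifolds by Sobolev estimates goes back to Sacker [20] and Moser [14]. The density argument in Lemma 6.1 is that of Leshno, Lin, Pinkus, and Schocken [10].

Section 2 contains the statements. Section 3 introduces the containers and the approximate solutions, which are corrected to an invariant manifold in Section 4. Section 5 compares an arbitrary weak solution with this manifold. We choose the network and prove the main theorem in Section 6, and deduce the corollaries in Section 7.

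**Notation.** $B$ is the closed unit ball of $\mathbb R^N$. We put $V=\{u\in H_0^1(\Omega)^3:\nabla\cdot u=0\}$ and $H^1_\Gamma=\{\psi\in H^1(\Omega):\psi|_\Gamma=0\}$. The symbol $\lesssim$ hides a constant independent of the small parameter under consideration.

## 2. Main results

A *weak solution* is a pair with
$$u\in C_w([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);V),\qquad T\in L^\infty(\Omega\times(0,\infty)),\qquad T+z\in L^2_{\rm loc}([0,\infty);H^1_\Gamma)$$
which satisfies (1.1) against test functions in $V\times H^1_\Gamma$, and for which
$$\frac1{2\mathrm{Pr}}\Big[\int_\Omega|u|^2\Big]_s^t+\int_s^t\!\!\int_\Omega|\nabla u|^2\le\mathrm{Ra}\int_s^t\!\!\int_\Omega Tu_3$$
holds for $s=0$ and almost every $s>0$, and all $t\ge s$. These are the usual Leray–Hopf solutions. We assume neither smallness nor uniqueness.

**Assumption 2.1.** $N\ge2$, $0<\lambda_0<1$, and $F\in C^\infty(\mathbb R^N\times[0,1];\mathbb R^N)$ satisfies $F(x,\lambda)=-x$ whenever $|x|\ge1$ or $\lambda\le\lambda_0$.

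**Remark 2.1.** This is a normalization. Any smooth family pointing inward on a sphere can be rescaled and joined to $-x$ by convex combinations, outside the sphere and before the beginning of its parameter interval.

**Theorem 2.2.** *Let $F$ satisfy Assumption 2.1, let $r\ge1$ be an integer, and let $\sigma,\mathrm{Pr}_0>0$. There exist a container $\Omega$ and constants $\mathrm{Ra}_*,\kappa,c>0$ with the following property. For each $\mathrm{Pr}\ge\mathrm{Pr}_0$ there are $C^r$ maps*
$$\tilde F:B\times[0,1]\to\mathbb R^N,\qquad \iota:B\times[0,1]\to V\times H^1(\Omega)$$
*such that the following holds for all $\mathrm{Ra}=\lambda\mathrm{Ra}_*$ with $0\le\lambda\le1$.*

1. *$\iota(\cdot,\lambda)$ is an embedding, $\tilde F\cdot x<0$ on $\partial B$, and $\iota(\cdot,\lambda)$ maps solutions of*
$$x'=\kappa\tilde F(x,\lambda)\tag{2.1}$$
*to weak solutions of (1.1)–(1.2).*
2. *$\|\tilde F-F\|_{C^r(B\times[\lambda_0,1])}<\sigma$. For $\lambda\le\lambda_0$, (2.1) has a stable equilibrium which attracts all of $B$.*
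3. *For every weak solution there are a solution $x(t)$ of (2.1) and a constant $C$ such that, for all large $t$,*
$$\|(u,T)(t)-\iota(x(t),\lambda)\|_{L^2}\le Ce^{-ct}.$$
4. *The image of an asymptotically stable compact invariant set of (2.1) is asymptotically stable in $L^2$ among weak solutions.*

In the corollaries, $\mathrm{Pr}>0$ is arbitrary and fixed, and convergence is in $L^2$.

**Corollary 2.3 (Landau–Hopf scenario).** *Let $n\ge1$ and $0<\sigma<1/4$. There are a container and $\mathrm{Ra}_1>0$ such that, with $\mu=\mathrm{Ra}/\mathrm{Ra}_1$, the following holds for $k=1,\dots,n$.*

1. *For $0\le\mu\le1-\sigma$, all weak solutions converge to one stable steady state.*
2. *For $\mu\in I_k=[k+\sigma,k+1-\sigma]$, there is an asymptotically stable invariant $k$-torus. Every weak solution converges to it or to one of $2^k-1$ unstable invariant tori of lower dimension.*
3. *For all $\mu\in I_k$ outside a set of measure less than $\sigma$, the motion on the $k$-torus is quasi-periodic with $k$ rationally independent frequencies.*

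**Corollary 2.4 (Regimes in any order).** *Let $M_1,\dots,M_n$ be closed connected manifolds carrying smooth $C^1$-structurally stable flows. There are a container and intervals $J_1<\dots<J_n$ such that, for $\mathrm{Ra}\in J_k$, there is an asymptotically stable invariant manifold whose flow is orbit equivalent to that on $M_k$. Every weak solution converges to it or to one of finitely many unstable steady states. There are no such unstable states if $M_k$ is a point.*

**Corollary 2.5 (Newhouse phenomenon).** *There is a container which has infinitely many asymptotically stable periodic orbits for a residual set of Rayleigh numbers in some interval.*

**Remark 2.2.** Take Anosov flows and points alternately in Corollary 2.4. The fluid then passes any prescribed number of times from a chaotic regime, with no stable steady or periodic solution, back to a globally attracting steady state.

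**Remark 2.3.** The container depends on the scenario and has many handles, and the range of $\mathrm{Ra}$ is bounded. We make no claim about a given simple container, such as a box, or about the limit $\mathrm{Ra}\to\infty$.

## 3. Approximate solutions

A *network* is a finite connected simple graph whose vertices are divided into *cells* $1,\dots,N$, *hot* vertices, and *cold* vertices, all three kinds being present. Each edge $e=(a,b)$ has an orientation, a height $z_e\in(-\frac12,\frac12)$, a resistance $R_e>0$, and a conductance $K_e>0$.

For $\theta\in\mathbb R^N$, put $\theta_a=1$ at hot vertices and $\theta_a=-1$ at cold ones. Let $\mathcal C$ be the space of edge fluxes $Q=(Q_e)$ with zero net flux at every vertex. Define $Q(\theta,\lambda)$ as the minimizer on $\mathcal C$ of
$$\mathcal E(Q)=\frac12\sum_eR_eQ_e^2-\lambda\sum_{e=(a,b)}(\theta_a-\theta_b)z_eQ_e.$$
Equivalently, it is the only $Q\in\mathcal C$ for which there are numbers $p_a$ with
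$$R_eQ_e=p_a-p_b+\lambda(\theta_a-\theta_b)z_e.\tag{3.1}$$
The *box model* is the smooth vector field
$$G_i(\theta,\lambda)=\sum_{e=(a,i)}J_e-\sum_{e=(i,b)}J_e,\qquad J_e=\frac{Q_e}2\Big(\theta_a+\theta_b+(\theta_a-\theta_b)\coth\frac{Q_e}{2K_e}\Big).\tag{3.2}$$
The heat flux $J_e$ is the one familiar from Scharfetter and Gummel [21].

Until the end of Section 5 we fix a network with distinct heights. Choose points $X_a\in\mathbb R^2$, no three collinear, and let $L_e=|X_b-X_a|$. For an ellipse $\omega$ with semi-axes $\alpha,\beta$, the solution of $-\Delta\varpi=1$ in $H_0^1(\omega)$ has integral $I=\pi\alpha^3\beta^3/(4\alpha^2+4\beta^2)$. Thus ellipses of area $S$ attain every $I\in(0,S^2/8\pi]$. We may therefore fix a large $\varkappa$ and centered ellipses $\omega_e$ with
$$S_e=K_eL_e,\qquad I_e=L_e/(\varkappa R_e).$$
For small $\varepsilon>0$ put
$$\Lambda=\log(1/\varepsilon),\qquad\eta=\Lambda\varepsilon,\qquad\mathrm{Ra}_*=\varkappa\varepsilon^{-2},\qquad m=\varepsilon^2/\mathrm{Pr}.$$
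All estimates below are uniform in $\mathrm{Pr}\ge\mathrm{Pr}_0$.

The *tower* $a$ is the vertical cylinder over the disc of radius $\eta$ about $X_a$. Its range of $z$ is $(-\frac12,\frac12)$ for a cell, $(-1,\frac12)$ for a hot vertex, and $(-\frac12,1)$ for a cold one. With $n_e$ the horizontal unit vector from $X_a$ to $X_b$, the *pipe* $e$ is
$$\{(X_a,z_e)+sn_e+\varepsilon y_1\,e_3\times n_e+\varepsilon y_2e_3:\ 0<s<L_e,\ y\in\omega_e\}.$$
Its *free part* is $\eta<s<L_e-\eta$, and the rest forms its two *ends*. Let $\Omega$ be the union of all towers and pipes, and $P$ the union of the free parts. For small $\varepsilon$ the pipes are disjoint, and each meets only its own two towers, with transversal boundaries. Hence $\Omega$ is a container.

From now on $(\cdot,\cdot)$, $\|\cdot\|$, and $\|\cdot\|_q$ refer to the measure $\varepsilon^{-2}dX$, and $\|\cdot\|_P$ is the $L^2$ norm on $P$. We put $\|u\|_V=\varepsilon\|\nabla u\|$. For $u\in V$, let $Q_e(u)$ be $\varepsilon^{-2}$ times the flux through a section of the free part of $e$. Then $Q(u)\in\mathcal C$. Since $(\int_{\omega_e}f)^2\le I_e\int_{\omega_e}|\nabla f|^2$ on $H^1_0(\omega_e)$,
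$$\|u\|_V^2\ge\sum_e(L_e-2\eta)\,Q_e(u)^2/I_e.\tag{3.3}$$

Let $\ell_a$ equal $1$ on the tower $a$ and its adjacent pipe ends, equal $0$ on all other towers and ends, and be continuous and affine in $s$ on free parts. Its gradient is bounded and vanishes outside $P$. Put
$$\ell(\theta)=\sum_a\theta_a\ell_a,\qquad Y=\{\phi\in H^1_\Gamma:(\phi,\ell_i)=0\text{ for }1\le i\le N\},\qquad\|\phi\|_Y=\|\nabla\phi\|.$$
The matrix $\mathsf M=((\ell_i,\ell_j))_{i,j\le N}$ equals $\pi\Lambda^2\,\mathrm{Id}+O(1)$. Every $T\in -z+H^1_\Gamma$ is uniquely of the form $\ell(\theta)+\phi$ with $\phi\in Y$. On a tower or pipe, a bar denotes the mean over cross-sections.

**Lemma 3.1.** *For $u,v,w\in V$, $\phi\in Y$, and bounded $\theta$, we have*

- (a) $\|u\|\lesssim\Lambda\|u\|_V$ *and* $\|u\|_P\lesssim\|u\|_V$;
- (b) $\|\phi\|\lesssim\|\phi\|_Y$, *and* $|\bar\phi|\lesssim\Lambda^{-1}\|\phi\|_Y$ *on towers and pipe ends*;
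- (c) $\|\phi u\|+|(\ell(\theta)u,\nabla\phi)|\lesssim\|u\|_V\|\phi\|_Y$;
- (d) $\varepsilon^2|(u\cdot\nabla v,w)|\lesssim\eta^{1/2}\|u\|_V\|v\|_V\|w\|_V$;
- (e) $|(\phi,u_3)|\lesssim\Lambda^{-1}\|u\|_V\|\phi\|_Y$;
- (f) $(\ell(\theta),u_3)=\sum_{e=(a,b)}(\theta_a-\theta_b)z_eQ_e(u)+O(\varepsilon\|u\|_V)$.

*Proof.* We normalize the $V$ and $Y$ norms to one.

(a) For a large fixed $C$, at least half of any ball of radius $C\eta$ lies outside $\Omega$. Apply Poincaré's inequality on these balls, and on the sections of $P$.

(b) Let $c_a$ be the mean of $\phi$ over the tower $a$. There $\pi\Lambda^2\int|\bar\phi'|^2dz\le1$, so $|\bar\phi-c_a|\lesssim\Lambda^{-1}$. On a pipe, $|\bar\phi(s)-\bar\phi(s')|\lesssim|s-s'|^{1/2}$. On both, $\|\phi-\bar\phi\|\lesssim\eta$.

The portion $0<s<\eta/2$ of a pipe lies in its tower $a$ and has measure comparable to $\eta$. The mean of $\phi$ over it is therefore $c_a+O(\Lambda^{-1}+\eta^{1/2})$. Consequently, the pipe mean $\bar\phi$ is $c_a+O(\Lambda^{-1})$ on that end and $c_a+O(1)$ on the whole pipe.

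For a hot or cold tower, the boundary condition gives $|c_a|\lesssim\Lambda^{-1}$. For a cell, $(\phi,\ell_i)=0$ gives $\Lambda^2|c_i|\lesssim1+\max_a|c_a|$. Hence $\max_a|c_a|\lesssim\Lambda^{-1}$, which proves (b) and also $|\bar\phi|\lesssim1$ on $P$.

(c), (d) Sobolev's inequality and interpolation with (a) give
$$\|u\|_6\lesssim\varepsilon^{-1/3},\qquad\|u\|_3\lesssim\Lambda^{1/2}\varepsilon^{-1/6}.$$
This proves (d). Now cut a tower or pipe into blocks whose length is comparable to its width. The function $\phi-\bar\phi$ has mean zero on each block. Summing the scale-invariant Sobolev–Poincaré inequalities, we get $\|\phi-\bar\phi\|_6\lesssim\varepsilon^{2/3}$, so that $\|(\phi-\bar\phi)u\|\lesssim\eta^{1/2}$. By (a) and (b), $\|\bar\phi u\|\lesssim1$. Finally, $(\ell u,\nabla\phi)=-(u\cdot\nabla\ell,\phi)=O(\|u\|_P\|\phi\|)$.

(e) Let $A$ be a union of intervals of length $O(\varepsilon)$ containing all heights occupied by pipes, and let $\zeta(z)=\int_0^z1_A$. Then
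$$(1_A\phi,u_3)=-(\zeta u,\nabla\phi)=O(\varepsilon\Lambda).$$
For $z\notin A$, the horizontal section of $\Omega$ consists of tower discs. By the divergence theorem, the normalized flux through each disc is a signed sum of some $Q_e(u)$, and is $O(1)$ by (3.3). Thus $\bar\phi$ contributes $O(\Lambda^{-1})$, while $\phi-\bar\phi$ contributes $O(\eta\Lambda)$.

(f) Use $(\ell,u_3)=-(zu,\nabla\ell)$ and $z=z_e+O(\varepsilon)$ on the pipe $e$. $\square$

Put $\mathcal J(u,T;\psi)=(uT-\nabla T,\nabla\psi)$. With $T=\ell(\theta)+\phi$ and $\mathrm{Ra}=\lambda\mathrm{Ra}_*$, the problem (1.1)–(1.2) becomes
$$
\begin{cases}
m(u_t+u\cdot\nabla u,v)+\varepsilon^2(\nabla u,\nabla v)=\lambda\varkappa(T,v_3),&v\in V,\\
(\phi_t,\psi)=\mathcal J(u,T;\psi),&\psi\in Y,\\
(\mathsf M\theta')_i=\mathcal J(u,T;\ell_i),&1\le i\le N.
\end{cases}\tag{3.4}
$$
For $\xi=(\theta,\lambda)$, we define the approximate solution $u_0(\xi)\in V$, $T_0(\xi)=\ell(\theta)+\phi_0(\xi)$ with $\phi_0\in Y$, by
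$$\varepsilon^2(\nabla u_0,\nabla v)=\lambda\varkappa(\ell(\theta),v_3)\quad(v\in V),\qquad\mathcal J(u_0,T_0;\psi)=0\quad(\psi\in Y).\tag{3.5}$$
Since $(u_0\phi,\nabla\phi)=0$, these are two successive linear problems with coercivity constant one. By the Lax–Milgram theorem, Lemma 3.1(c), (f), and differentiation of (3.5), the map $\xi\mapsto(u_0,\phi_0)\in V\times Y$ is smooth. This map and each of its derivatives are bounded on compact sets, uniformly in $\varepsilon$.

**Lemma 3.2.** *The functions $G_i^\varepsilon=\mathcal J(u_0,T_0;\ell_i)$ converge to $G_i$ in $C^\infty_{\rm loc}$ as $\varepsilon\to0$.*

*Proof.* All their derivatives are locally bounded, so it suffices to fix $\xi$. Write $Q=Q(\xi)$.

We first construct $v\in V$ with
$$Q(v)=Q,\qquad\|v\|_V^2\le\sum_eL_eQ_e^2/I_e+o(1).\tag{3.6}$$
Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac12,\infty)$. Let $k$ be a bump function of integral one, supported in the disc of radius $\frac12$. In the pipe $e$ and the tower $a$, respectively, take
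$$\frac{Q_e}{I_e}\chi\Big(\frac s\eta\Big)\chi\Big(\frac{L_e-s}\eta\Big)\varpi_e(y)\,n_e,\qquad \Lambda^{-2}k\Big(\frac{(X_1,X_2)-X_a}\eta\Big)\sum_{e\ni a}\pm Q_e\,\chi\Big(\frac{z-z_e}\eta\Big)e_3,$$
with the plus sign for incoming edges. These fields belong to $H^1_0(\Omega)^3$ because $Q\in\mathcal C$. Their values of $\varepsilon^2\|\nabla\cdot\|^2$ are $L_eQ_e^2/I_e+o(1)$ and $O(\Lambda^{-4})$, respectively, where $\nabla$ is the full gradient.

The divergence of their sum has norm $O(\eta^{-1/2})$. It is supported in the disjoint balls of radius $\eta$ about the points $(X_a,z_e)$, and has mean zero on each. On a ball, every $f\in L^2$ of mean zero is the divergence of a field in $H^1_0$ whose gradient has norm at most $C\|f\|$, with $C$ independent of the radius [4, Section III.3]. Subtracting these fields costs $O(\varepsilon\eta^{-1/2})$ in norm and changes nothing on $P$. This gives (3.6).

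Now $u_0$ minimizes $\frac12\|u\|_V^2-\lambda\varkappa(\ell(\theta),u_3)$. By (3.3), (3.6), and Lemma 3.1(f), we have $\mathcal E(Q(u_0))\le\mathcal E(Q)+o(1)$. Strict convexity yields $Q(u_0)\to Q$.

The normalized flux of $u_0T_0-\nabla T_0$ through a section of a free part is
$$j_e(s)=Q_e(u_0)\bar T_0-S_e\bar T_0'+r_e(s),\qquad\int|r_e|\,ds\le\|u_0\|_P\|T_0-\bar T_0\|_P\lesssim\varepsilon.$$
Let $\psi\in C_c^\infty(0,L_e)$, regarded as a function on $\Omega$. There are $c_i=O(\Lambda^{-2})$ with $\psi-\sum c_i\ell_i\in Y$. By (3.5),
$$\int j_e\psi'\,ds=\sum_ic_iG_i^\varepsilon\to0.$$
The functions $\bar T_0$ are bounded in $H^1(0,L_e)$. For any weak limit $T_*$, it follows that $Q_eT_*-S_eT_*'$ is constant. Moreover, $T_*(0)=\theta_a$ and $T_*(L_e)=\theta_b$ by Lemma 3.1(b). Solving this equation shows that the constant is $J_e$. Since $G_i^\varepsilon$ is the signed sum of the averages of $j_e$ over the adjacent free parts, the lemma follows. $\square$

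## 4. Energy estimate

We now correct (3.5) to an invariant manifold which is jointly smooth in $\theta$ and $\lambda$. Put $\mathcal K=\{|\theta|\le3\sqrt N\}\times[0,1]$ and $\partial=\partial_\theta$.

**Proposition 4.1.** *Let $r\ge1$. For small $\varepsilon$ there are $C^r$ maps $(U,\Phi):\mathcal K\to V\times Y$ and $h:\mathbb R^N\times[0,1]\to\mathbb R^N$ with*
$$\|(U,\Phi)\|_{C^r}\lesssim1,\qquad\|h\|_{C^r}\lesssim\Lambda^{-2},\qquad\pi\Lambda^2h\to G\ \text{ in }C^r(\mathcal K),$$
*such that $U$ and $\Theta=\ell(\theta)+\Phi$ satisfy on $\mathcal K$*
$$
\begin{cases}
m(h\cdot\partial U+U\cdot\nabla U,v)+\varepsilon^2(\nabla U,\nabla v)=\lambda\varkappa(\Theta,v_3),&v\in V,\\
(h\cdot\partial\Phi,\psi)=\mathcal J(U,\Theta;\psi),&\psi\in Y,\\
(\mathsf Mh)_i=\mathcal J(U,\Theta;\ell_i).
\end{cases}\tag{4.1}
$$

*Proof.* Regard $\mathcal K$ as a subset of a large torus $\mathbb T$ of dimension $N+1$. Compose the coefficients $\lambda,\ell,u_0,\phi_0$ with a fixed smooth map $\mathbb T\to\mathbb R^{N+1}$ which is the identity near $\mathcal K$. We solve (4.1) on $\mathbb T$ in the form
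$$U=u_0+\Lambda^{-1/2}w_1,\qquad\Phi=\phi_0+w_2,\qquad w=(w_1,w_2):\mathbb T\to Z:=V\times Y.$$
The third equation defines $h=\mathfrak h(\xi,w)$. Multiply the first equation by $\Lambda^{1/2}$, add the second, and use (3.5). For $y=(v,\psi)\in Z$ we obtain
$$\langle\mathcal R(w),y\rangle:=[\mathfrak h\cdot\partial w,y]+a_\xi(w,y)-\langle\mathcal N(\xi,w),y\rangle=0,\tag{4.2}$$
where
$$
\begin{aligned}
{}[w,y]&=m(w_1,v)+(w_2,\psi),\\
a_\xi(w,y)&=\varepsilon^2(\nabla w_1,\nabla v)+(\nabla w_2-u_0w_2,\nabla\psi),\\
\langle\mathcal N,y\rangle&=\Lambda^{1/2}\{\lambda\varkappa(\Phi,v_3)-m(U\cdot\nabla U+\mathfrak h\cdot\partial u_0,v)\}+\Lambda^{-1/2}(w_1\Theta,\nabla\psi)-(\mathfrak h\cdot\partial\phi_0,\psi).
\end{aligned}
$$
Lemma 3.1 gives three facts.

- The symmetric form $[\cdot,\cdot]$ is uniformly bounded on $Z$.
- The form $a_\xi$ and its $\xi$-derivatives are uniformly bounded, and $a_\xi(w,w)=\|w\|_Z^2$.
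- $\mathfrak h$ and $\mathcal N$ are polynomials of degree at most two in $w$, with values in $\mathbb R^N$ and $Z'$. Their coefficients, with all $\xi$-derivatives, are $O(\Lambda^{-2})$ and $O(\Lambda^{-1/2})$, respectively.

Fix an integer $k>r+1+(N+1)/2$. Bounded bilinear maps act boundedly on $H^k(\mathbb T)$, and
$$\|\partial_\xi^\alpha(f\,\partial g)-f\,\partial_\xi^\alpha\partial g\|_{L^2}\lesssim\|f\|_{H^k}\|g\|_{H^k}\qquad(|\alpha|\le k).$$
The Fourier proofs of these statements apply without change to Hilbert-valued functions. Put
$$|w|_k^2=\sum_{|\alpha|\le k}\gamma^{|\alpha|}\int_{\mathbb T}\|\partial_\xi^\alpha w\|_Z^2\,d\xi.$$
For smooth $w$ with $|w|_k\le1$, we estimate
$$\mathcal I(w)=\sum_{|\alpha|\le k}\gamma^{|\alpha|}\int_{\mathbb T}\langle\partial_\xi^\alpha\mathcal R(w),\partial_\xi^\alpha w\rangle\,d\xi.$$
The form $a_\xi$ contributes at least $(1-C\gamma^{1/2})|w|_k^2$. We fix $\gamma\in(0,1)$, independently of $\varepsilon$, so that $C\gamma^{1/2}\le\frac14$. For the transport term, integration by parts gives
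$$\int_{\mathbb T}[\mathfrak h\cdot\partial\,\partial_\xi^\alpha w,\partial_\xi^\alpha w]\,d\xi=-\frac12\int_{\mathbb T}\operatorname{div}_\theta\{\mathfrak h(\xi,w(\xi))\}\,[\partial_\xi^\alpha w,\partial_\xi^\alpha w]\,d\xi.$$
This term and the commutators are $O(\Lambda^{-2})|w|_k^2$. The term $\mathcal N$ contributes $O(\Lambda^{-1/2})|w|_k$. Hence, for small $\varepsilon$,
$$\mathcal I(w)\ge\tfrac12|w|_k^2-C_1\Lambda^{-1/2}|w|_k.\tag{4.3}$$

Take increasing finite-dimensional spaces $Z_n$ with dense union in $Z$. Let $\mathcal Z_n$ consist of the $Z_n$-valued trigonometric polynomials of degree at most $n$. By (4.3) and Brouwer's theorem, there is $w^n\in\mathcal Z_n$ with $|w^n|_k\le3C_1\Lambda^{-1/2}$ such that $\mathcal R(w^n)$ annihilates $\mathcal Z_n$ in the above weighted pairing. This pairing differs from the $L^2$ pairing by a Fourier multiplier which is invertible on $\mathcal Z_n$. Thus $\int\langle\mathcal R(w^n),y\rangle\,d\xi=0$ for $y\in\mathcal Z_n$.

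Keep $\varepsilon$ fixed and pass to a weak limit $w$ in $H^k(\mathbb T;Z)$. For each $\xi$, the values $w^n(\xi)$ and $\partial w^n(\xi)$ converge weakly in $Z$, with uniform bounds, and hence strongly in $L^4(\Omega)$. Dominated convergence gives (4.2). Finally, $\|w\|_{C^r}\lesssim\Lambda^{-1/2}$, so that $\pi\Lambda^2h=G^\varepsilon+O(\Lambda^{-1/2})$ in $C^r(\mathcal K)$. Lemma 3.2 completes the proof, with $h$ extended periodically. $\square$

**Remark 4.1.** If $\theta'=h(\theta,\lambda)$ in $\mathcal K$, then $(U,\Theta)(\theta(t),\lambda)$ solves (3.4) and is $C^1$ in time with values in $V\times H^1$. It therefore satisfies the energy equality. Moreover, $\mathcal J(U,\Theta;\psi)=(h\cdot\partial\Theta,\psi)$ for all $\psi\in H^1_\Gamma$, with $h\cdot\partial\Theta\in L^2$. The drift term vanishes for $\psi=(\pm\Theta-l)_+$ with $l\ge1$, so Stampacchia's truncation argument bounds $\Theta$ in $L^\infty$, uniformly on $\mathcal K$. Thus we obtain weak solutions in the sense of Section 2.

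## 5. Error estimate

**Proposition 5.1.** *There is $c>0$ such that the following holds for small $\varepsilon$ and $\lambda\in[0,1]$. For every weak solution there is a solution $\theta_*$ of $\theta_*'=h(\theta_*,\lambda)$ such that, for large $t$, $|\theta_*(t)|<3\sqrt N$ and*
$$\|(u,T)(t)-(U,\Theta)(\theta_*(t),\lambda)\|\le Ce^{-ct}.\tag{5.1}$$
*If $\mathcal A\subset\{|\theta|<3\sqrt N\}$ is an asymptotically stable compact invariant set of $h$, then its image under $(U,\Theta)$ is asymptotically stable among weak solutions.*

*Proof.* Since $T$ is bounded, $T_t\in L^2_{\rm loc}((H^1_\Gamma)')$, and we may test its equation with $(\pm T-1)_+$. The drift terms vanish, so $\|(|T|-1)_+\|$ decays exponentially. Choose an admissible starting time $t_0$ for the energy inequality after which this norm is at most one. Write $T=\ell(\theta)+\phi$. For $t\ge t_0$,
$$\|T\|_P\lesssim1,\qquad|(\mathsf M\theta)_i|=|(T-\ell(0),\ell_i)|\le\pi\Lambda^2+O(\Lambda).\tag{5.2}$$
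In particular, $|\theta|\le2\sqrt N$. Also $\theta\in H^1_{\rm loc}$ by (3.4).

Evaluate $U,\Phi,\Theta,h$ at $(\theta(t),\lambda)$ and put
$$v=u-U,\qquad\psi=T-\Theta\in Y,\qquad d=\theta'-h.$$
The third equations of (3.4) and (4.1) give $(\mathsf Md)_i=(vT+U\psi-\nabla\psi,\nabla\ell_i)$. By (5.2) and Lemma 3.1,
$$|d|\lesssim\Lambda^{-2}(\|v\|_V+\|\psi\|_Y).\tag{5.3}$$

We have $U_t=(h+d)\cdot\partial U$, and similarly for $\Phi$. In particular $U\in H^1_{\rm loc}(V)$ is an admissible test function. Combine the energy inequality, the equation for $u$ tested with $U$, and (4.1) tested with $v$. In integrated form, this gives
$$\frac m2\frac{\rm d}{{\rm d}t}\|v\|^2+\|v\|_V^2\le\lambda\varkappa(\psi,v_3)-m(v\cdot\nabla U,v)-m(d\cdot\partial U,v).\tag{5.4}$$
Since $uT-U\Theta=u\psi+v\Theta$ and $(u\psi,\nabla\psi)=0$, we also have
$$\frac12\frac{\rm d}{{\rm d}t}\|\psi\|^2+\|\psi\|_Y^2=(v\Theta,\nabla\psi)-(d\cdot\partial\Phi,\psi).\tag{5.5}$$

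Define the energy and the dissipation by
$$E=\Lambda m\|v\|^2+\|\psi\|^2,\qquad D=\Lambda\|v\|_V^2+\|\psi\|_Y^2.$$
Then $E\lesssim D$. Add $\Lambda$ times (5.4) to (5.5). By Lemma 3.1 and (5.3), the right-hand side is at most
$$C\big(\|v\|_V\|\psi\|_Y+\Lambda\eta^{1/2}\|v\|_V^2+m\Lambda^3|d|\|v\|_V+|d|\|\psi\|_Y\big)\lesssim\Lambda^{-1/2}D.$$
No smallness of $v$ or $\psi$ has been used. Therefore $E(t)+\int_s^tD\le E(s)$ for $s=t_0$ and almost every $s>t_0$, and all $t\ge s$. Iterating over time intervals of fixed length, we get
$$E(t)+\int_t^\infty D\lesssim E(t_0)e^{-2c_0(t-t_0)},\tag{5.6}$$
with $c_0>0$ independent of $\varepsilon$.

Shift time so that $t_0=0$. Let $S_t$ be the flow of $h$. The Lipschitz constant $L\lesssim\Lambda^{-2}$ of $h$ is less than $c_0/4$ for small $\varepsilon$. The curve $y(t)=S_{-t}\theta(t)$ satisfies $|y'|\le e^{Lt}|d|$. By (5.3) and (5.6), it has a limit $y_\infty$, and $\theta_*(t)=S_ty_\infty$ satisfies
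$$|\theta(t)-\theta_*(t)|\lesssim E(0)^{1/2}e^{(2L-c_0)t}.\tag{5.7}$$
This proves (5.1) with $c=c_0/2$.

On the image of $\mathcal A$ we have $|\Theta|\le1$, because $\|(|T|-1)_+\|$ decays exponentially along complete bounded orbits. For data near this image we can thus take $t_0=0$. For fixed $\varepsilon$, both $E(0)$ and $\operatorname{dist}(\theta(0),\mathcal A)$ tend to zero with the distance of the data from the image. The last assertion follows from (5.6) and (5.7). $\square$

## 6. Choice of the network

Put $\rho(t)=t/\sinh t$. This function is even and decreases on $[0,\infty)$ from $\rho(0)=1$. It decays exponentially with all its derivatives. Let $\mathcal G$ be the set of finite sums of vector fields
$$c\,\rho\big(\lambda(w\cdot x+b)\big)\,e_i,\qquad c\ne0,\quad w\in\mathbb R^N,\quad b\in\mathbb R,\tag{6.1}$$
where $e_1,\dots,e_N$ is the standard basis.

**Lemma 6.1.** *Let $F$ satisfy Assumption 2.1, and let $r\ge1$ and $\sigma>0$. There is $g\in\mathcal G$ such that $H=-x+g$ satisfies*
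$$\|H-F\|_{C^r(B\times[\lambda_0,1])}<\sigma,\tag{6.2}$$
$$H\cdot x<0\quad\text{for }|x|\ge1,\ 0\le\lambda\le1,\tag{6.3}$$
$$(\partial_xH)y\cdot y<-\tfrac12\quad\text{for }x\in B,\ |y|=1,\ 0\le\lambda\le\lambda_0.\tag{6.4}$$

*Proof.* On $\Pi=[-2,2]^N\times[-1,1]$, define
$$f(y',y_0)=F(y'/y_0,|y_0|)+y'/y_0,\qquad f(y',0)=0.$$
This function vanishes for $|y_0|\le\lambda_0$. It is smooth and even, and $f(\lambda x,\lambda)=F(x,\lambda)+x$.

Consider the closed span in $C^r(\Pi)$ of the functions $y\mapsto\rho(\omega\cdot y)$, $\omega\in\mathbb R^{N+1}$. It contains their $\omega$-derivatives at $\omega=0$, namely $\rho^{(|\alpha|)}(0)y^\alpha$. In terms of Bernoulli numbers, $\rho^{(2j)}(0)=(2-4^j)B_{2j}\ne0$. The span therefore contains all even polynomials, and hence all smooth even functions.

Approximating $f$, we find $g_1\in\mathcal G$ with
$$\|g_1-x-F\|_{C^r(B\times[0,1])}\ \text{as small as we wish},\qquad|g_1|\le\tfrac12\ \text{ if }|x|\ge1\text{ and }\lambda\max_i|x_i|\le2.$$
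In particular, $-x+g_1$ satisfies (6.2) and (6.4). Let $M\ge1$ be an integer with $|g_1|\le M$ everywhere. For a large integer $a$, put $b_j=2+j/a$ and
$$(g_2)_i=-M^2\sum_{j=0}^{aM}\big\{\rho(\lambda a(x_i-b_j))-\rho(\lambda a(x_i+b_j))\big\}.$$
We take $g=g_1+g_2$. Since $g_2\to0$ in $C^r(B\times[\lambda_0,1])$ as $a\to\infty$, (6.2) holds. On $B$, the matrix $\partial_xg_2$ is diagonal with nonpositive entries, so (6.4) holds.

The product of $x_i$ with each expression in braces is nonnegative, so $g_2\cdot x\le0$ everywhere. This gives (6.3) if $|x|>M$ or $\lambda\max_i|x_i|\le2$. In the remaining case, by oddness we may suppose that $\lambda x_i>2$ and $2<x_i\le M$ for some $i$. Choose $j$ with $a|x_i-b_j|\le1$. The corresponding expression in braces is at least $\rho(1)-\rho(2a)\ge\frac12$. Hence $g_2\cdot x\le-M^2\le-g_1\cdot x$, and (6.3) follows. $\square$

**Lemma 6.2.** *For each $g\in\mathcal G$ there is a smooth nonnegative diagonal matrix $\mathsf D(x,\lambda)$ such that, for every $\delta\in(0,1)$, some network satisfies*
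$$\delta^{-1}G(\delta x,\lambda)=-x+g(x,\lambda)-\delta\,\mathsf D(x,\lambda)x.\tag{6.5}$$

*Proof.* Let $\tau=\pm1$, $\alpha,\beta\in\mathbb R^N$, and $\nu>0$. A *star* with data $(\tau,\alpha,\beta)$ consists of a new vertex of temperature $-\tau$, the hub, and $N$ new vertices of temperature $\tau$, the ports. There is an edge from the hub to the port $j$ at height $z_j'$, and an edge from that port to the cell $j$ at height $z_j$, where
$$z_j=-\nu\alpha_j,\qquad z_j'=\tfrac12(z_j-\tau\nu\delta\beta_j).$$
Both edges have resistance $\nu/2$ and conductance $K_{j\tau}$. We take $\nu$ so small that the heights lie in $(-\frac12,\frac12)$.

The two edges carry the same flux $Q_j$. For $\theta=\delta x$, the sum of their equations (3.1) is
$$\nu Q_j=p_{\rm hub}-p_j+\nu\delta\lambda(\alpha_jx_j+\beta_j).$$
If all cell pressures $p_j$ vanish, the balance at the hub gives
$$Q_j=\delta\lambda q_j(x),\qquad q_j(x)=\alpha_jx_j+\beta_j-\frac1N\sum_l(\alpha_lx_l+\beta_l).$$

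We attach stars in groups of four, with data $(\tau,\alpha,\beta)$ and $(\tau,-\alpha,-\beta)$ for $\tau=\pm1$. The fluxes of each group cancel at every cell. By uniqueness, the above formulas therefore give the solution of (3.1), however many groups are attached. By (3.2), one group contributes
$$\sum_{\tau=\pm1}(\tau-\delta x_j)\,\lambda q_j\coth\frac{\delta\lambda q_j}{2K_{j\tau}}\tag{6.6}$$
to $\delta^{-1}G_j(\delta x,\lambda)$, with the continuous extension understood when $\lambda q_j=0$.

Consider a term (6.1). Since $N\ge2$, we can choose $\alpha,\beta$ so that $q_i=|c|(w\cdot x+b)$. Take $K_{j\tau}=\delta$ for $j\ne i$. Take $K_{i\tau}=\delta|c|$ if $\tau=\operatorname{sgn}c$, and $K_{i\tau}=\delta|c|/2$ otherwise. Because $\coth(t/2)-\coth t=1/\sinh t$, the part of (6.6) with the factor $\tau$ is exactly the $j$-th component of (6.1). The remaining part is $-\delta x_j$ times a positive smooth function independent of $\delta$.

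We attach one such group for each term of $g$. A last group with $\alpha=\beta=0$ and $K_{j\tau}=\frac14$ contributes $-x_j$. $\square$

*Proof of Theorem 2.2.* Choose $g$ by Lemma 6.1. Fix $\delta$ so small that the field (6.5) satisfies (6.2) and (6.4). It satisfies (6.3) because $\mathsf D\ge0$.

Restrict (6.3) to $1\le|x|\le3\sqrt N/\delta$. The three conditions are then open with respect to $G\in C^r(\mathcal K)$. Since $G$ depends smoothly on the heights, we may perturb the heights to make them distinct. By Proposition 4.1, for small $\varepsilon$ the three conditions also hold for
$$\tilde F(x,\lambda)=\pi\Lambda^2\delta^{-1}h(\delta x,\lambda).$$
Fix such an $\varepsilon$ for which Proposition 5.1 applies, and put
$$\kappa=(\pi\Lambda^2)^{-1},\qquad\iota(x,\lambda)=(U,\Theta)(\delta x,\lambda).$$
The continuous affine map $(u,\ell(\theta)+\phi)\mapsto\theta/\delta$ is a left inverse of $\iota(\cdot,\lambda)$, which is therefore an embedding. Remark 4.1 and (6.3) give assertion 1. By (6.4), the flow contracts $B$ for $\lambda\le\lambda_0$. With (6.2), this gives assertion 2. By (6.3), every orbit in $|x|\le3\sqrt N/\delta$ enters $B$ and stays there. Assertions 3 and 4 now follow from Proposition 5.1. $\square$

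## 7. Routes to chaos

We use two standard facts.

- A compact $r$-normally hyperbolic invariant manifold persists under $C^r$-small perturbations. The perturbed manifold is $C^r$-close, jointly in any parameters, and is the maximal invariant set in a fixed neighborhood [3, 5].
- The chain recurrent set of an inward-pointing field on $B$ is upper semicontinuous in the field.

If the chain recurrent set is a finite disjoint union of such manifolds, it follows that every orbit of a nearby field converges to one of their continuations.

We also need a form of the classical theorem on perturbed linear flows on tori (see [14]). We include the proof because we have only one parameter and finite smoothness.

**Lemma 7.1.** *Let $I$ be a compact interval and $\omega_0(\mu)=(1,\mu,\dots,\mu^{k-1})$. There is $r=r(k)$ with the following property. The field $\omega_0(\mu)+f_0(\varphi,\mu)$ on $(\mathbb R/2\pi\mathbb Z)^k$ is $C^1$-conjugate to a constant field with rationally independent components, for all $\mu\in I$ outside a set whose measure tends to zero with $\|f_0\|_{C^r}$.*

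*Proof.* For $s\ge k$, let $|f|_s$ be the maximum of $\sup|\partial_\mu^a\partial_\varphi^\beta f|$ over $a\le k$ and $a+|\beta|\le s$. Put $\tau=k(k+1)$ and $n_{j+1}=n_j^{3/2}$, with $n_0$ large. Let $\chi$ be smooth and even, vanish near $0$, and equal $1$ outside $(-1,1)$. For all $\mu\in I$, define
$$g_j=-\sum_{0<|l|\le n_j}\frac{\chi(n_j^\tau\,l\cdot\omega_j)}{{\rm i}\,l\cdot\omega_j}\hat f_j(l)e^{{\rm i}l\cdot\varphi},\qquad\omega_{j+1}=\omega_j+\hat f_j(0),$$
$$f_{j+1}=\Big(\sum_{|l|>n_j}\hat f_j(l)e^{{\rm i}l\cdot\varphi}+f_j\cdot\partial_\varphi g_j\Big)\circ({\rm id}+g_j)^{-1}.$$
The map ${\rm id}+g_j$ transforms $\omega_j+f_j$ into $\omega_{j+1}+f_{j+1}$ whenever
$$|l\cdot\omega_j(\mu)|\ge n_j^{-\tau}\qquad(0<|l|\le n_j).\tag{7.1}$$

While $\omega_j$ is bounded in $C^k$, we have $|g_j|_{s+1}\lesssim n_j^A|f_j|_s$ for $k\le s\le r$, with a large $A>\tau+1$ depending only on $k$. While $n_j^A|f_j|_{k+1}$ is small, the tame product and composition inequalities give
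$$|f_{j+1}|_{k+1}\lesssim n_j^A|f_j|_{k+1}^2+n_j^{A-r}|f_j|_r,\qquad|f_{j+1}|_r\lesssim n_j^A|f_j|_r.$$
For $r\ge9A$, the bounds $|f_j|_{k+1}\le n_j^{-3A}$ and $|f_j|_r\le n_j^{3A}$ thus propagate. The compositions of the maps ${\rm id}+g_j$ converge in $C^1$ to a diffeomorphism. The $\omega_j$ stay $C^k$-close to $\omega_0$ and converge to some $\omega_\infty$. If (7.1) holds for all $j$, then $l\cdot\omega_\infty\ne0$ for all $l\ne0$, because $|\omega_\infty-\omega_j|\lesssim n_j^{-3A}$.

For $l\ne0$, the functions $l\cdot\omega_j/|l|$ are uniformly bounded in $C^k(I)$. At each point, one of their derivatives of order less than $k$ is bounded away from zero. For such functions, the set where the modulus is below $t\le1$ has measure $O(t^{1/k})$, by Pyartli's sublevel estimate [17]. The excluded parameters therefore have measure at most $C\sum_jn_j^{k-\tau/k}\lesssim n_0^{-1}$. We may let $n_0\to\infty$ as $\|f_0\|_{C^r}\to0$. $\square$

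*Proof of Corollary 2.3.* Put $\mu=(n+1)\lambda$ and $\mathrm{Ra}_1=\mathrm{Ra}_*/(n+1)$. On $\mathbb C^n=\mathbb R^{2n}$, consider the field
$$W_j(x,\mu)=(\mu-j+{\rm i}\mu^{j-1}-L|x_j|^2)x_j,\qquad1\le j\le n,$$
where $L$ is so large that $W\cdot x<0$ for $|x|\ge\frac12$. Let $F=\chi W-(1-\chi)x$, where $0\le\chi\le1$ is smooth, $\chi=1$ if $|x|\le\frac12$ and $\mu\ge\frac12$, and $\chi=0$ if $|x|\ge1$ or $\mu\le\frac14$. Apply Theorem 2.2 with $r$ large and a sufficiently small error.

For $\mu\le1-\sigma$ we have $F\cdot x\le-\sigma|x|^2$. The origin is thus a globally attracting hyperbolic equilibrium, and assertion 1 follows.

For $\mu\in I_k$, the chain recurrent set of $F$ consists of the tori
$$\{L|x_j|^2=\mu-j\ \text{ for }j\in S,\quad x_j=0\ \text{ for }j\notin S\},\qquad S\subset\{1,\dots,k\}.$$
They are normally hyperbolic of every order. The one with $S=\{1,\dots,k\}$ attracts, and each of the others has an unstable normal direction. This gives assertion 2. On the continuation of the attracting torus, the field is a small perturbation of $(1,\mu,\dots,\mu^{k-1})$, jointly in the angles and in $\mu$. Lemma 7.1 gives assertion 3. $\square$

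*Proof of Corollary 2.4.* Embed each $M_k$ in $\{|x|<\frac12\}\subset\mathbb R^N$ with codimension at least two. Choose a smooth function $\Psi_k$ which equals $\frac12\operatorname{dist}(x,M_k)^2$ near $M_k$ and $\frac12|x|^2$ for $|x|\ge1$, and whose other critical points are nondegenerate. On a connected cobordism with nonempty incoming boundary, critical points of index zero can be cancelled [12, Theorem 8.1]. We may therefore assume that none of these other points is a local minimum. If $M_k$ is a point, we take $\Psi_k=\frac12|x|^2$.

Extend the given field on $M_k$ to a field $W_k$ supported near $M_k$. For small fixed $\nu>0$, the chain recurrent set of $F_k=-\nabla\Psi_k+\nu W_k$ is contained in the union of the attracting normally hyperbolic manifold $M_k$ and finitely many unstable hyperbolic equilibria. Join $-x,F_1,\dots,F_n$ by a partition of unity in $\lambda$, so that $F=F_k$ on an interval. Theorem 2.2, the two facts above, and structural stability give the result. $\square$

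*Proof of Corollary 2.5.* By Newhouse [15] and Robinson [18], a $C^3$ family of surface diffeomorphisms which nondegenerately unfolds a quadratic homoclinic tangency of a dissipative saddle has infinitely many sinks for a residual set of parameters in some interval. The hypothesis is open in the $C^3$ topology of families.

Take such a smooth family of orientation-preserving diffeomorphisms of a disc, equal to the identity near the boundary. Suspend it in a solid torus inside $B\subset\mathbb R^3$, and cut off to satisfy Assumption 2.1. Apply Theorem 2.2 with $r\ge3$ and $\sigma$ small. The return maps of $\tilde F$ still satisfy the hypothesis, and their sinks give asymptotically stable periodic orbits by assertion 4. $\square$

## References

1. M. Cadiot, The Navier–Stokes equations are chaotic, arXiv:2612.09214.
2. J.-P. Eckmann, Roads to turbulence in dissipative dynamical systems, Rev. Mod. Phys. 53 (1981).
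3. N. Fenichel, Persistence and smoothness of invariant manifolds for flows, Indiana Univ. Math. J. 21 (1971).
4. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
5. M. Hirsch, C. Pugh, and M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.
6. E. Hopf, A mathematical example displaying features of turbulence, Comm. Pure Appl. Math. 1 (1948).
7. A. Yu. Kolesov, N. Kh. Rozov, and V. A. Sadovnichii, Mathematical aspects of the theory of development of turbulence in the sense of Landau, Russian Math. Surveys 63 (2008).
8. A. N. Kulikov, Bifurcations of invariant tori in second-order quasilinear evolution equations in Hilbert spaces and scenarios of transition to turbulence, Itogi Nauki Tekh. Sovrem. Mat. Prilozh. Temat. Obz. 168 (2019).
9. L. D. Landau, On the problem of turbulence, Dokl. Akad. Nauk SSSR 44 (1944).
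10. M. Leshno, V. Ya. Lin, A. Pinkus, and S. Schocken, Multilayer feedforward networks with a nonpolynomial activation function can approximate any function, Neural Networks 6 (1993).
11. E. Marušić-Paloka, Rigorous justification of the Kirchhoff law for junction of thin pipes filled with viscous fluid, Asymptot. Anal. 33 (2003).
12. J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton Univ. Press, 1965.
13. Y. Morita, Reaction-diffusion systems in nonconvex domains: invariant manifold and reduced form, J. Dynam. Differential Equations 2 (1990).
14. J. Moser, A rapidly convergent iteration method and non-linear partial differential equations I, II, Ann. Scuola Norm. Sup. Pisa 20 (1966).
15. S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, Publ. Math. IHÉS 50 (1979).
16. P. Poláčik, Complicated dynamics in scalar semilinear parabolic equations in higher space dimension, J. Differential Equations 89 (1991).
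17. A. S. Pyartli, Diophantine approximations on submanifolds of Euclidean space, Funct. Anal. Appl. 3 (1969).
18. C. Robinson, Bifurcation to infinitely many sinks, Comm. Math. Phys. 90 (1983).
19. D. Ruelle and F. Takens, On the nature of turbulence, Comm. Math. Phys. 20 (1971).
20. R. J. Sacker, A new approach to the perturbation theory of invariant surfaces, Comm. Pure Appl. Math. 18 (1965).
21. D. L. Scharfetter and H. K. Gummel, Large-signal analysis of a silicon Read diode oscillator, IEEE Trans. Electron Devices 16 (1969).
22. H. Stommel, Thermohaline convection with two stable regimes of flow, Tellus 13 (1961).
23. H. Ueno and T. Iguchi, A mathematical justification of a thin film approximation for the flow down an inclined plane, arXiv preprint, 2015.
24. S. Vakulenko, Strange attractors for Oberbeck–Boussinesq model, arXiv:1901.01254.
25. S. Vakulenko and I. Sudakov, Complex bifurcations in Bénard–Marangoni convection, arXiv:1511.03326.
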